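# Contragredients of $C_1$-cofinite modules and ribbon categories for quasi-lisse vertex operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a simple, self-contragredient, strongly finitely generated vertex operator algebra of CFT type with finitely many irreducible ordinary modules. We prove that submodules and contragredients of $C_1$-cofinite $V$-modules are $C_1$-cofinite. These modules therefore form an abelian ribbon category. This proves the Creutzig–McRae–Yang conjecture for integer-graded quasi-lisse vertex operator algebras. We also determine exactly when the category of grading-restricted generalized modules is finite.

## 1. Introduction

Throughout, $V=\bigoplus_{n\in\mathbb N}V_n$ is a vertex operator algebra with $V_0=\mathbb C\mathbf 1$ that is strongly generated by finitely many vectors. The last condition is equivalent to $C_1$-cofiniteness of $V$ in Li's sense [KL].

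A *module* is a grading-restricted generalized $V$-module, and $\mathcal M$ is the category of modules. For a module $M$, let $M'$ be its contragredient and let $C_1(M)$ be the span of the spaces $u_{-1}M$ with $u$ of positive weight. Let $\mathcal C\subset\mathcal M$ be the full subcategory of *$C_1$-cofinite* modules, those with $\dim M/C_1(M)<\infty$.

### Previous results

Huang [H1] proved that $\mathcal M$ is a finite abelian category if a sufficiently high Zhu algebra $A_N(V)$ is finite-dimensional (his Condition 2). He proved that $\mathcal M$ is a braided tensor category if, in addition, all irreducible modules are $\mathbb R$-graded and $C_1$-cofinite (his Condition 3). These conditions force $\mathcal M=\mathcal C$, and they hold when $V$ is $C_2$-cofinite.

The strongest general results since then are the following.

* **Huang [H3, Theorem 1.2].** For every vertex operator algebra, $\mathcal C$ is a braided monoidal category with the structure of [HLZ]. It is not known in general to be abelian; see [MN].
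* **McRae [Mc], building on Etingof–Penneys [EP].** Suppose $V$ is simple, $V\cong V'$, *and $\mathcal C$ is closed under contragredients*. Then $\mathcal C$ is a locally finite abelian ribbon category, with duals given by contragredients.

McRae's closure hypothesis is automatic for $C_2$-cofinite $V$. Beyond that case it has been checked for particular families.

The natural next class is that of quasi-lisse algebras, whose associated varieties have finitely many symplectic leaves. They have finitely many irreducible modules [AK]. However, Creutzig, McRae and Yang showed that Condition 3 can fail for them, and that $\mathcal M$ need not be closed under tensor products. They conjectured that $\mathcal C$ is closed under contragredients when $V$ is simple, self-contragredient and quasi-lisse [CMY, Conjecture 1.1].

### New results

**Theorem A.** *Suppose that $V$ is simple, $V\cong V'$, and $V$ has finitely many irreducible modules. Then $\mathcal C$ is closed under submodules and contragredients. Consequently $\mathcal C$ is a Serre subcategory of $\mathcal M$ and a locally finite abelian ribbon category. In particular, this holds for every simple self-contragredient quasi-lisse $V$.*

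**Theorem B.** *The category $\mathcal M$ is finite abelian if and only if Zhu's algebra $A(V)$ has a smallest two-sided ideal of finite codimension.*

**Corollary C.** *Suppose that $V$ is simple, $V\cong V'$, and $A(V)$ has such an ideal; for example, $\dim A(V)<\infty$. Then $\mathcal C$ is a finite ribbon tensor category. If $V$ is rational, then $\mathcal C$ is a ribbon fusion category.*

Thus, for simple self-contragredient $V$, the conclusions of [H1] hold for $\mathcal C$, together with rigidity, without Condition 3 and with a weaker Condition 2.

We treat integer gradings only, as in [H1], whereas [CMY] also allows half-integer gradings. We do not claim that every quasi-lisse algebra satisfies the condition of Theorem B.

### Outline

In §2 we attach to each module a *slope*, which takes finitely many values and vanishes exactly on $\mathcal C$. In §3 we show that $\mathcal C$ acts associatively on all of $\mathcal M$. This lets us compute with $X'$ before knowing that it lies in $\mathcal C$. In §4 we use linear relations among braids to embed $X'$ in a $C_1$-cofinite module. In §5 the same relations show that the maximal slope of a submodule of a $C_1$-cofinite module is zero. Theorem B is proved in §6.

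## 2. Slopes

In §§2–5, $V$ has finitely many irreducible modules. Every module $M$ then has finite length $\ell(M)$ [H1, §3].

Write $|m|$ for the weight of a homogeneous vector. Let $M_{\le d}$ be the sum of the weight spaces whose weights have real part at most $d$, and let $\overline M$ be the product of all the weight spaces. Choose $h_-\le h_+$ so that the lowest weights of irreducible modules have real parts in $[h_-,h_+]$. Then all weights of modules have real part at least $h_-$, and $\ell(M)\le\dim M_{\le h_+}<\infty$.

Fix a finite set $\Gamma$ of homogeneous strong generators of positive weight. The modes $a_n$ with $a\in\Gamma$ are the *generator modes*. The letter $C$ denotes constants that may change from line to line.

For $u\in V$ and a rational function $f$ with expansion $\sum c_n(t-p)^n$ at $p$, put $u[f]_p=\sum c_nu_n$. If $f=\sum c_nt^n$ near $\infty$, put $u[f]_\infty=\sum c_nu_n$, acting on $\overline M$.

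Intertwining operators may be logarithmic. One of type $\binom{M}{M_1\,M_2}$ satisfies
$$u[f]_\infty\,\mathcal Y(m_1,1)m_2=\mathcal Y(u[f]_1m_1,1)m_2+\mathcal Y(m_1,1)\,u[f]_0m_2 \tag{1}$$
for $f\in\mathbb C[t^{\pm1},(t-1)^{-1}]$. Conversely, every bilinear map to $\overline M$ satisfying (1) comes from a unique intertwining operator [HLZ, Part III].

Call $\mathcal Y$ *surjective* if its coefficients span $M$. In that case the vectors $\mathcal Y(m_1,1)m_2$ project to a spanning set of each $M_{\le d}$. Indeed, the span of their projections is $L(0)$-stable by (1), hence graded. By the $L(0)$-conjugation formula, it contains all coefficients lying in $M_{\le d}$.

### The functors $\Phi_s$

For $0<s\le1$, put $\delta(u_n)=n+1-s|u|$. Let $\mathfrak n_s$ be the set of modes with $\delta<0$, and define a right exact functor by
$$\Phi_s(M)=M/\mathfrak n_sM.$$
By the commutator formula, $[u_m,v_n]$ is a combination of modes of vectors of weight less than $|u|+|v|$, each satisfying
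$$\delta\le\delta(u_m)+\delta(v_n)-(1-s). \tag{2}$$

**Lemma 2.1.** *For any weak module $M$, the space $\mathfrak n_sM$ is spanned by the images of the generator modes in $\mathfrak n_s$.*

*Proof.* Let $u_n\in\mathfrak n_s$ and use induction on $|u|$. If $u=\mathbf 1$, then $u_n=0$. Otherwise we may take $u=a_{-k}v$ with $a\in\Gamma$ and $k\ge1$.

By the iterate formula, $u_nm$ is a finite combination of vectors $a_iv_jm$ and $v_ja_im$ with $i+j=n-k$. For these,
$$\delta(a_i)+\delta(v_j)=\delta(u_n)-(k-1)(1-s)<0 .$$
So one of the two factors lies in $\mathfrak n_s$; move it to the left. The induction hypothesis applies to $v_j$ if that is the factor moved, and to the commutator by (2). ∎

The set $\mathfrak n_1$ consists of the weight-raising modes. Let $H$ be a generalized module whose weights lie in a finite union of sets $\lambda+\mathbb N$, and suppose $\dim\Phi_1(H)<\infty$. By Lemma 2.1, $H$ is spanned by monomials in raising generator modes applied to $\dim\Phi_1(H)$ homogeneous vectors. Hence $H\in\mathcal M$. Counting monomials in $H_{\le h_+}$ gives the first of the inequalities
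$$\ell(H)\le C_V\dim\Phi_1(H),\qquad \dim\Phi_1(M)\le C_V\,\ell(M)\quad(M\in\mathcal M), \tag{3}$$
where $C_V$ depends only on $V$. The second holds because $\Phi_1$ is right exact and sends an irreducible module to its lowest weight space.

By Lemma 2.1, $\Phi_s$ is constant on each interval $(s',s'']$ between consecutive points of the finite set $\{k/|a|: a\in\Gamma,\ 0\le k\le|a|\}$. On the first interval, $\Phi_s(M)=M/C_1(M)$. Define the **slope** of $M$ by
$$\mu(M)=\max\big(\{0\}\cup\{s:\dim\Phi_s(M)=\infty\}\big).$$
It takes finitely many values, all less than $1$. Moreover, $\Phi_s(M)$ is finite-dimensional exactly when $s>\mu(M)$, and
$$\mu(M)=0\iff M\in\mathcal C .$$

### The filtration

We use Li's increasing filtration [Li]. Fix a finite-dimensional graded generating subspace $G_0M$. Let $G_pM$ be the span of the vectors $u^1_{n_1}\cdots u^k_{n_k}m$ with $m\in G_0M$ and $\sum|u^i|\le p$.

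Each $a_n$ induces an operator of degree $|a|$ on $\operatorname{gr}M$. These operators commute, by the commutator formula. They generate $\operatorname{gr}M$ from $G_0M$, by the iterate formula. In particular, $a_n$ acts as zero on $\operatorname{gr}M$ for $n\gg0$.

**Lemma 2.2.**

(a) *If $Z\in\mathcal C$, then $Z_{\le d}\subset G_{d+C}Z$ for all $d$.*

(b) *If $a\in\Gamma$ and $n+1>\mu(M)|a|$, then $a_n$ is nilpotent on $\operatorname{gr}M$.*

*Proof.* Let $\mu(M)<s<1$. By Lemma 2.1 and induction on weight, $M$ is spanned by monomials in generator modes from $\mathfrak n_s$ applied to finitely many homogeneous vectors. There is a constant $\kappa>1-s$ such that each of these modes $b_j$ raises weight by at least $\kappa|b|$. Thus
$$M_{\le d}\subset G_{d/\kappa+C}M .$$
For small $s$ we can take $\kappa=1$, which proves (a).

For (b), choose $s$ with $s|a|\le n+1$. For $m\in G_0M$ we have $a_n^km\in M_{\le k(1-s)|a|+C}$. For large $k$, this space lies in $G_{k|a|-1}M$. ∎

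**Proposition 2.3.** *Let $Z\in\mathcal C$ and $M,N\in\mathcal M$, and let $\mathcal Y$ be an intertwining operator of type $\binom{M}{Z\,N}$.*

(a) *If $\mathcal Y$ is surjective, then $\mu(M)\le\mu(N)$.*

(b) *Suppose that $M$ is a submodule of $Z$, and that some $\nu_0\in N$ satisfies $\mathcal Y(m,x)\nu_0=e^{xL(-1)}m$ for all $m\in M$. Then $\mu(M)=0$ or $\mu(M)<\mu(N)$.*

*Proof.* Fix $s\in(0,1)$ with $s\ge\mu(N)$. For $a\in\Gamma$ with $s|a|\in\mathbb Z$, put $\chi_a=a_{s|a|-1}$. By (2), these modes act on $\Phi_s(M)$ and commute there. Let $P=\mathbb C[\chi_a]$, graded by $\deg\chi_a=|a|$. An element of degree $p$ raises weight by $(1-s)p$.

Define $F:Z\otimes N\to\overline{\Phi_s(M)}$ by letting $F(w\otimes\nu)$ be the class of $e^{-L(-1)}\mathcal Y(w,1)\nu$. Consider the operators
$$\rho(a,f)=a[f]_0\otimes1+1\otimes a[f]_{-1}\qquad(a\in\Gamma),$$
where either $f=t^n$ with $n<0$, or $f=(t+1)^n$ with $n+1\le s|a|$. Translating (1) gives
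$$F\circ\rho(a,f)=\begin{cases}\chi_aF&\text{if }n+1=s|a|,\\0&\text{otherwise.}\end{cases}\tag{4}$$

We claim that $\operatorname{gr}(Z\otimes N)=\operatorname{gr}Z\otimes\operatorname{gr}N$ is finitely generated over the commutative algebra generated by the symbols of these operators.

Let $\mathcal N$ be the span of the symbols of $a_n\otimes1$ for $n\ge0$ and of $1\otimes a_n$ for $n+1>s|a|$. By Lemma 2.2, $\mathcal N$ is a finite-dimensional space of commuting nilpotent operators. Modulo $\mathcal N$, each remaining symbol $1\otimes a_n$ equals the symbol of $\rho(a,(t+1)^n)$. Each remaining symbol $a_n\otimes1$ differs from that of $\rho(a,t^n)$ by a finite combination of symbols $1\otimes a_j$. So the $\rho(a,f)$ and $\mathcal N$ together span the symbols of all generator modes. The claim follows.

By the claim and induction on $p$, there are finitely many $y_j\in Z\otimes N$ such that $G_p(Z\otimes N)$ lies in the span of the vectors
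$$\rho(a^1,f_1)\cdots\rho(a^k,f_k)\,y_j,\qquad\textstyle\sum|a^i|\le p.$$
By (4),
$$F\big(G_p(Z\otimes N)\big)\subset D_p:=\sum_jP_{\le p}\,F(y_j). \tag{5}$$

(a) Take $s$ irrational. Then $P=\mathbb C$, so $F$ has finite-dimensional image. This image projects onto every $\Phi_s(M)_{\le d}$, so $\mu(M)<s$. Now let $s$ decrease to $\mu(N)$.

(b) The Rees ring $\bigoplus_pP_{\le p}\hbar^p$ is Noetherian, and $\bigoplus_pD_p\hbar^p$ is a finitely generated module over it. Hence the submodule $\bigoplus_p(D_p\cap\Phi_s(M))\hbar^p$ is finitely generated. Its generators involve only finitely many weights, so
$$D_p\cap\Phi_s(M)\subset\Phi_s(M)_{\le(1-s)p+C}.$$

On the other hand, $F(m\otimes\nu_0)$ is the class of $m$ for every $m\in M$. Lemma 2.2(a) and (5) therefore give $\Phi_s(M)_{\le d}\subset D_{d+C}$. Combining the two inclusions,
$$\Phi_s(M)_{\le d}\subset\Phi_s(M)_{\le(1-s)d+C}\quad\text{for all }d.$$
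Thus $\Phi_s(M)$ has bounded weights, and $\mu(M)<s$. If $\mu(M)$ were positive and at least $\mu(N)$, the choice $s=\mu(M)$ would give a contradiction. ∎

## 3. The action of $\mathcal C$ on $\mathcal M$

This section adapts methods of Nahm [N], Huang [H2], Miyamoto [Mi1] and [HLZ]. We give the proofs because two of the modules in each correlation function need not be $C_1$-cofinite.

**Lemma 3.1.** *Let $X\in\mathcal C$ and $N\in\mathcal M$. Let $H$ be a generalized module with weights in a finite union of sets $\lambda+\mathbb N$. If there is a surjective intertwining operator of type $\binom{H}{X\,N}$, then $H\in\mathcal M$ and $\ell(H)\le K_X\,\ell(N)$, where $K_X$ depends only on $X$.*

*Proof.* For each $d$ we have a surjection $X\otimes N\to\Phi_1(H)_{\le d}$. By (1), it kills the image of $u[f]_1\otimes1+1\otimes u[f]_0$ whenever $f=O(t^{|u|-2})$ at infinity.

Taking $f=t^j$ with $j\le|u|-2$, we can replace $w\otimes u_j\nu$ by tensors whose second factor has lower weight. Taking $f=t^{|u|-1}/(t-1)$ with $|u|>0$, we can replace $u_{-1}w\otimes\nu$ by tensors whose first factor has lower weight and whose second factor has no higher weight. By induction,
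$$\dim\Phi_1(H)\le\dim\big(X/C_1(X)\big)\cdot\dim\Phi_1(N).$$
Now apply (3). ∎

Choose such a surjective intertwining operator whose target has maximal length, and call the target $X\boxtimes N$. This operator is universal among intertwining operators with target in $\mathcal M$. Indeed, given another one with target $B$, the joint image in $(X\boxtimes N)\oplus B$ projects isomorphically onto $X\boxtimes N$, by maximality.

We obtain a bilinear functor $\boxtimes:\mathcal C\times\mathcal M\to\mathcal M$ that preserves surjections in each variable. By Proposition 2.3(a),
$$\mu(X\boxtimes N)\le\mu(N). \tag{6}$$
In particular, $\boxtimes$ restricts to the usual tensor product on $\mathcal C$.

**Theorem 3.2.** *The functor $\boxtimes$ makes $\mathcal M$ a left $\mathcal C$-module category, extending the monoidal structure of $\mathcal C$.*

*Proof.* **Step 1: correlators.** Let $n\in\{3,4\}$, $M_1,\dots,M_{n-1}\in\mathcal C$ and $M_n,B\in\mathcal M$. Put $z_n=0$ and
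$$R=\mathbb C[z_i,(z_i-z_j)^{-1}: i<j],\qquad T=B'\otimes M_1\otimes\dots\otimes M_n.$$
Let $E$ be the quotient of $R\otimes T$ by the Ward relations
$$u[f]_\infty^*\,v=\sum_{i=1}^n u[f]^{(i)}_{z_i}v,\qquad f\in R[t,(t-z_1)^{-1},\dots,(t-z_n)^{-1}]. \tag{7}$$
Here $*$ denotes the transposed action on $B'$, and $(i)$ denotes the action on $M_i$.

The operators $\partial_{z_i}+L(-1)^{(i)}$, for $i<n$, preserve these relations and define a flat connection on $E$. A *correlator* is a solution of this connection: an $R$-linear map $F$ from $E$ to analytic functions on $z_1>\dots>z_{n-1}>0$, with $\partial_{z_i}F(v)=F(L(-1)^{(i)}v)$ for $v\in T$.

We use two reductions on homogeneous tensors $b'\otimes m_1\otimes\dots\otimes m_n$.

* **(R1)** Take $f=t^j$. For $j\le|u|-2$, this removes a raising mode from $m_n$. For $j\ge|u|$, it removes a raising mode from $b'$. In both cases $|b'|+|m_n|$ decreases.
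* **(R2)** Take $f=(t/z_i)^{|u|}/(t-z_i)$, with $i<n$ and $|u|>0$. This removes $u_{-1}$ from $m_i$. It decreases $\sum_{l<n}|m_l|$ and increases neither $|b'|$ nor $|m_n|$.

Put $T_k=B'_{\le k}\otimes M_1\otimes\dots\otimes M_{n-1}\otimes(M_n)_{\le k}$. By (R1) and (3), $T_k$ spans $E$ for large $k$. By (R2), the $R$-span of each $T_k$ is finitely generated. So $E$ is a finite-rank vector bundle with a flat connection.

**Step 2: convergence.** Fix a full bracketing of $1,\dots,n$. For each bracket $I=I_1I_2$, put $x_I=z_{\max I_1}-z_{\max I_2}$. For a proper bracket $I$, let $I^+$ be the next larger bracket and put $q_I=x_I/x_{I^+}$. The $q_I$ and the outermost $x_I$ form a coordinate system. Near $q=0$, each $z_i-z_j$ is a unit times the product of the $q_I$ with $i,j\in I$.

For a proper bracket $I$ and a homogeneous tensor $v$, put
$$N_I(v)=\begin{cases}\sum_{l\in I}|m_l|&\text{if }n\in I,\\ \sum_{l<n}|m_l|&\text{if }n\notin I,\end{cases}\qquad \tilde v=q_I^{\lfloor\operatorname{Re}N_I(v)\rfloor}v .$$
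Written in terms of the $\tilde v$, the reduction (R2) has coefficients regular along $q_I=0$. There are three cases.

* If $n\notin I$, the coefficient of $u_j^{(l)}$ for $l<n$ has order at least $-j-1$, while $N_I$ drops by $j+1$. The other coefficients are regular, and for those terms $N_I$ drops by $|u|$.
* If $n,i\in I$, the coefficient of $u_j^{(l)}$ for $l\in I$ has order at least $-j-1$, while $N_I$ drops by $j+1$. The other coefficients have order at least $-|u|$, while $N_I$ drops by $|u|$.
* If $n\in I$ and $i\notin I$, the coefficient of $u_j^{(l)}$ for $l\in I$ has order at least $|u|-j$, while $N_I$ rises by $|u|-j-1$. The other coefficients are regular, and $N_I$ is unchanged.

Hence the $\tilde v$ with $v\in T_k$ span a finitely generated lattice over the local ring of the divisor $q_I=0$. This lattice is stable under
$$q_I\partial_{q_I}=\sum_{l\in I}(z_l-z_{\max I})\partial_{z_l}.$$
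So the connection is regular along every divisor $q_I=0$. By [D, II.4.1], it has a fundamental matrix $\Psi=S\prod_Iq_I^{\Lambda_I}$ near $q=0$, with $S^{\pm1}$ meromorphic and the $\Lambda_I$ constant.

Let $g$ be a morphism to $B$ from the product of $M_1,\dots,M_n$ with this bracketing. Composing $g$ with the universal intertwining operators gives a formal series in powers of the $q_I$ and their logarithms, with exponents bounded below. By the Jacobi identity and the $L(-1)$-derivative property, this series is a formal solution of the connection.

Its product with $\Psi^{-1}$ has zero derivatives, so it is constant. The series therefore converges absolutely near $q=0$ and extends to a correlator $F_g$. The map $g\mapsto F_g$ is injective, because the universal intertwining operators are surjective.

**Step 3: for $n=3$ and either bracketing, every correlator $F$ is some $F_g$.** Let $I=\{i,i+1\}$ be the inner bracket, put $q=q_I$, and set the outermost coordinate equal to $1$. Then $z_{i+1}=p\in\{0,1\}$ and $z_i=p+q$, and the remaining point is $1-p$. Let $O$ be the tensor product of $B'$ with the module at $1-p$.

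Expanding $F$ at $q=0$ gives series $\mathcal Y(m,q)m'$ with coefficients in $O^*$, for $m\in M_i$ and $m'\in M_{i+1}$. Assign weight $\lambda$ to the coefficient of $q^{\lambda-|m|-|m'|}\log^jq$. Since $E$ has finite rank, the powers of $\log q$ are bounded and the weights lie in finitely many cosets of $\mathbb Z$.

We claim that the weights are bounded below. If $I=\{2,3\}$, then (R1) also has regular coefficients in terms of the $\tilde v$, because $u[t^j]_q=\sum_l\binom jlq^{j-l}u_l$. So one finitely generated lattice contains every $\tilde v$, and the claim follows.

Suppose $I=\{1,2\}$. By Step 2, the weights occurring on each $T_k$ are bounded below. Choose one, $\lambda$, with minimal real part, and take the highest power of $\log q$ that occurs with it on $T_k$. Evaluating on a suitable vector of $B'_{\le k}\otimes(M_3)_{\le k}$ gives a nonzero functional $\varphi$ on $M_1\otimes M_2$.

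The leading terms of (R2) show that $\varphi$ kills the images of
$$u[f]_1\otimes1+1\otimes u[f]_0,\qquad f\in\{t^{-1},(t-1)^{-1}\},\quad |u|>0 .$$
These images span a subspace independent of $k$. It has finite codimension, by induction on total weight, since $M_1,M_2\in\mathcal C$. The differential equation in $q$ gives $\varphi\circ\Theta=\lambda\varphi$, where
$$\Theta(m\otimes m')=(|m|+|m'|)\,m\otimes m'+L(-1)m\otimes m'.$$
Eigenvectors with distinct eigenvalues are independent, so $\lambda$ lies in a finite set independent of $k$. This proves the claim.

Let $H\subset O^*$ be the span of the coefficients of $\mathcal Y$. For $f\in\mathbb C[t^{\pm1},(t-1)^{-1}]$, let $u[f]$ act on $O^*$ as the transpose of $u[f]^*_\infty\otimes1-1\otimes u[f]_{1-p}$. Define modes by $u_j=u[(t-p)^j]$.

Relation (7) for $f=(t-p)^j(t-p-q)^l$, expanded in $q$, is exactly the Jacobi identity for $\mathcal Y$. It shows that $u_j$ preserves $H$ and shifts weights by $|u|-j-1$, and that $Y_H(\mathbf 1,x)=1$. Together with the differential equation, it shows that our weights are generalized $L(0)$-eigenvalues. By the claim, $Y_H$ is lower truncated.

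It remains to check the Jacobi identity for $Y_H$. For large $r$,
$$(x-q)^r\big(Y_H(u,x)\mathcal Y(m,q)-\mathcal Y(m,q)Y(u,x)\big)=0.$$
Take one coefficient of $x_0$ in the Jacobi identity for $Y_H(u,x_1)$ and $Y_H(v,x_2)$, and apply it to $\mathcal Y(m,q)m'$. After multiplication by a large power of $(x_1-q)(x_2-q)$, it follows from the same identity on $m'$. This factor can be cancelled because the powers of $q$ are bounded below.

Thus $H$ is a generalized module and $\mathcal Y$ is a surjective intertwining operator. By Lemma 3.1, $H\in\mathcal M$, so $H$ is a quotient of $M_i\boxtimes M_{i+1}$.

Finally, (7) for general $f$ gives $u[f]=u[f]_p$ on $H$. So the pairing $O\otimes H\to\mathbb C$ satisfies (1) and comes from an intertwining operator with target $B$. The resulting morphism $g$ has $F_g=F$ on our slice, hence everywhere.

**Step 4: coherence.** By Step 3 and Yoneda's lemma, there is a natural isomorphism
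$$\alpha:M_1\boxtimes(M_2\boxtimes M_3)\to(M_1\boxtimes M_2)\boxtimes M_3$$
characterized by $F_{g\alpha}=F_g$. For $M_3\in\mathcal C$, this is the characterization of the associator in [HLZ, H3].

For the triangle axiom, take $M_2=V$. The two relevant correlators agree when $m_2=\mathbf 1$, hence always by (R2).

For the pentagon, take $n=4$. Let $\beta$ be an edge of the pentagon and $g$ a morphism from its target to $B$. The two bracketings share one proper bracket $I$. Expand $F_g$ and $F_{g\beta}$ as the points of $I$ are scaled towards $z_{\max I}$. By regularity, the coefficients of these expansions are analytic in the remaining coordinates.

By absolute convergence, we can compute the coefficients by summing the double series of Step 2 with the intermediate weight at $I$ fixed. Each coefficient is then a finite sum of products of a matrix coefficient of one intertwining operator with a correlator for $n=3$. By the definition of $\alpha$, these factors are the same for $F_g$ and $F_{g\beta}$. Hence $F_g=F_{g\beta}$.

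The two paths around the pentagon therefore have the same correlator. They are equal by the injectivity in Step 2. ∎

## 4. Contragredients embed in $C_1$-cofinite modules

In §§4–5, $V$ is also simple and $V\cong V'$. We now write $\otimes$ for $\boxtimes$ and $X^n$ for $X^{\boxtimes n}$, and we suppress associativity and unit isomorphisms. The braiding of $\mathcal C$ is $c$. Kernels and images are taken in $\mathcal M$. Note that $\mathcal C$ is closed under quotients and extensions.

The adjoint operation on intertwining operators [HLZ, Part II] gives an isomorphism
$$\operatorname{Hom}(X\otimes N,B)\cong\operatorname{Hom}(X\otimes B',N'),$$
natural in $X\in\mathcal C$ and $N,B\in\mathcal M$. So $X\otimes-$ has the right adjoint $R_X(B)=(X\otimes B')'$, and $R_X(V)=X'$. Let $\epsilon_X:X\otimes X'\to V$ be the counit.

By naturality, $f\mapsto\epsilon_X(f\otimes1)$ is a bijection $\operatorname{Hom}(W,X)\to\operatorname{Hom}(W\otimes X',V)$. Since $V$ is simple,
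$$f\ne0\ \Longrightarrow\ \epsilon_X(f\otimes1)\text{ is surjective.}\tag{8}$$
It follows that $h\otimes f\ne0$ for nonzero morphisms $h,f$ of $\mathcal C$. Indeed, $h\otimes\epsilon_X(f\otimes1)$ is a surjection followed by $h$.

The next lemma is a form of the moderate growth idea of [EP].

**Lemma 4.1.** *Let $0\ne X\in\mathcal C$, and let $\gamma$ be $c_{X,X}$ or $c_{X,X}^{-1}$. There are $n\ge1$ and finitely many $e,a_j,b_j\in\operatorname{End}(X^n)$, with $e\neq0$ and each $b_j$ given by a braid, such that*
$$1_X\otimes e=\sum_j(1_X\otimes a_j)(\gamma\otimes1_{X^{n-1}})(1_X\otimes b_j).\tag{9}$$
*There are also such data satisfying*
$$e\otimes1_X=\sum_j(a_j\otimes1_X)(1_{X^{n-1}}\otimes\gamma)(b_j\otimes1_X).\tag{10}$$

*Proof.* Let $\gamma_i$ act as $\gamma$ on factors $i,i+1$ of $X^{n+1}$. Put $d_0=1$ and $d_j=\gamma_1\cdots\gamma_j$. Consider
$$\operatorname{End}(X^n)^{\oplus(n+1)}\to\operatorname{End}(X^{n+1}),\qquad(e_j)\mapsto\sum_{j=0}^n(1\otimes e_j)d_j.$$
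If this map were injective for every $n\ge1$, we would have $\dim\operatorname{End}(X^n)\ge n!$. But Lemma 3.1 gives $\dim\operatorname{End}(X^n)\le\ell(X^n)^2\le K_X^{2n}$.

So for some $n$ there is a nonzero $(e_j)$ in the kernel. Let $k$ be least with $e_k\ne0$. Then
$$1\otimes e_k=-\sum_{j>k}(1\otimes e_j)d_jd_k^{-1}.$$
The braid relations give $d_j\gamma_i=\gamma_{i+1}d_j$ for $i<j$. Hence
$$d_jd_k^{-1}=(\gamma_{k+1}^{-1}\cdots\gamma_2^{-1})\,\gamma_1\,(\gamma_2\cdots\gamma_j),$$
which proves (9). Numbering the factors from the right proves (10). ∎

For $X,W\in\mathcal C$, let $\sigma_W:W\otimes X'\to R_X(W)$ be the adjoint of
$$(1_W\otimes\epsilon_X)(c_{X,W}\otimes1):X\otimes W\otimes X'\to W,$$
and put $I_X(W)=\operatorname{im}\sigma_W$. Since $\sigma$ is natural in $W$, this defines a functor $I_X:\mathcal C\to\mathcal M$, with $I_X(V)=X'$.

The functor $I_X$ preserves surjections, because $-\otimes X'$ does. It preserves injections, because $R_X$ does. Therefore, for $h:W\to W_1$ in $\mathcal C$,
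$$I_X(\operatorname{im}h)\cong\operatorname{im}\big(\sigma_{W_1}(h\otimes1)\big).\tag{11}$$

The following lemma adapts the kernel argument of [Mc] so that $X'$ occurs only once.

**Lemma 4.2.** *If $0\ne X\in\mathcal C$, then $V$ is a quotient of $I_X(X)$.*

*Proof.* Let $\iota:K\to X\otimes X'$ be the kernel of $\sigma_X$. By adjunction,
$$(1_X\otimes\epsilon_X)(c_{X,X}\otimes1)(1_X\otimes\iota)=0.$$
Take (10) with $\gamma=c_{X,X}$ and tensor it with $1_{X'}$. Precompose with $1_{X^n}\otimes\iota$ and postcompose with $1_{X^n}\otimes\epsilon_X$. The right side becomes zero, so $e\otimes\epsilon_X\iota=0$.

Since $e\ne0$, the map $\epsilon_X\iota$ is not surjective. As $V$ is simple, it is zero. Hence $\epsilon_X$ factors through $I_X(X)$. ∎

**Lemma 4.3.** *For each nonzero $X\in\mathcal C$, there are a nonzero morphism $e_X$ and an object $U_X$ of $\mathcal C$ with the following property. For every morphism $k$ of $\mathcal C$, the module $I_X(\operatorname{im}(k\otimes e_X))$ is a subquotient of a finite direct sum of copies of $\operatorname{im}(k\otimes1_{U_X})$.*

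*Proof.* Take (10) with $\gamma=c_{X,X}^{-1}$. Put $e_X=e$, $U=U_X=X^{n-1}$ and $W=U\otimes X$. Compose (10) with $c_{X,W}$. Naturality and the identity $c_{X,W}=(1_U\otimes c_{X,X})(c_{X,U}\otimes1_X)$ give
$$c_{X,W}(1_X\otimes e)=\sum_j(\tilde a_j\otimes1_X)(1_X\otimes b_j),\qquad\tilde a_j=a_jc_{X,U}.$$

Put $\beta_j=(1_U\otimes\epsilon_X)(b_j\otimes1):W\otimes X'\to U$. For $k:W_0\to W_1$, the adjoint of $\sigma_{W_1\otimes W}(k\otimes e\otimes1)$ is then
$$\sum_j(1_{W_1}\otimes\tilde a_j)(c_{X,W_1}\otimes1_U)(1_X\otimes k\otimes\beta_j).$$
Hence $\sigma_{W_1\otimes W}(k\otimes e\otimes1)$ factors through the map with components $k\otimes\beta_j$. Each component has image in $\operatorname{im}(k\otimes1_U)$. Now apply (11). ∎

**Proposition 4.4.** *For every $X\in\mathcal C$, the contragredient $X'$ embeds in an object of $\mathcal C$.*

*Proof.* For a nonzero morphism $k$ of $\mathcal C$, let $\Omega(k)$ be the set of isomorphism classes of irreducible quotients of the modules $\operatorname{im}(g\otimes k)$, where $g$ ranges over the morphisms of $\mathcal C$. This set is nonempty. The braiding gives
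$$\Omega(k\otimes k_1)\subset\Omega(k)\cap\Omega(k_1).$$
Tensor products of nonzero morphisms are nonzero, and there are only finitely many irreducible modules. Hence some irreducible $L$ belongs to every $\Omega(k)$. It lies in $\mathcal C$, being a quotient of an object of $\mathcal C$.

Let $X\ne0$. Choose $g$ such that $L$ is a quotient of $\operatorname{im}(g\otimes e_X\otimes e_L)$. Then $I_L(L)$ is a quotient of $I_L(\operatorname{im}(g\otimes e_X\otimes e_L))$. By Lemmas 4.2 and 4.3 applied to $L$, the module $V$ is a composition factor of
$$J=\operatorname{im}(g\otimes e_X\otimes1_{U_L})\cong\operatorname{im}(h\otimes e_X),\qquad h=g\otimes1_{U_L}.$$
So $V$ embeds in a quotient $\bar J\in\mathcal C$ of $J$, and we obtain
$$X'=I_X(V)\hookrightarrow I_X(\bar J)\twoheadleftarrow I_X(J).$$

By Lemma 4.3 applied to $X$, the module $I_X(J)$ is a subquotient of an object of $\mathcal C$. Hence so is $X'$. Since $\mathcal C$ is closed under quotients, $X'$ embeds in an object of $\mathcal C$. ∎

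## 5. Proof of Theorem A

Let $s$ be the largest slope of a submodule of an object of $\mathcal C$. It exists because the slope takes finitely many values. By Proposition 4.4,
$$\mu(X')\le s\qquad\text{for all }X\in\mathcal C.\tag{12}$$
It suffices to show that $s=0$.

Suppose $s>0$. Choose $M\subset Z$ with $Z\in\mathcal C$ and $\mu(M)=s$, and let $\pi:Z\to Q=Z/M$ be the quotient map. Then $Q\in\mathcal C$, and $Q\ne0$ because $M\notin\mathcal C$.

Take relation (9) for $Q$, with $\gamma=c_{Q,Q}$. Let $b_j^Z$ be the braid $b_j$ acting on $Z^n$. Define $\phi:Z\otimes Z^n\to Z\otimes Q^n$ by
$$\phi=1_Z\otimes e\pi^{\otimes n}-\sum_j(1_Z\otimes a_j\pi^{\otimes n})(c_{Z,Z}\otimes1)(1_Z\otimes b_j^Z).$$
By naturality and (9), we have $(\pi\otimes1)\phi=0$. Moreover, every term of the sum factors through $\pi\otimes1_{Z^n}$, because
$$(1_Z\otimes\pi)c_{Z,Z}=c_{Q,Z}(\pi\otimes1_Z).$$

Put $N=Z^n\otimes(Q^n)'$, and define
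$$\psi=(1_Z\otimes\epsilon_{Q^n})(\phi\otimes1):Z\otimes N\to Z,\qquad g=\epsilon_{Q^n}(e\pi^{\otimes n}\otimes1):N\to V.$$
The two properties of $\phi$ give
$$\pi\psi=0,\qquad\psi=1_Z\otimes g-\psi_1(\pi\otimes1_N)$$
for some morphism $\psi_1$. The first identity shows that $\psi$ corresponds to an intertwining operator $\mathcal Y$ of type $\binom{M}{Z\,N}$.

By (8), $g$ is surjective; choose $\nu_0\in N$ with $g(\nu_0)=\mathbf 1$. The unit isomorphism $Z\otimes V\to Z$ corresponds to the intertwining operator $(w,v)\mapsto e^{xL(-1)}Y(v,-x)w$. Since $\pi$ kills $M$, the second identity gives
$$\mathcal Y(m,x)\nu_0=e^{xL(-1)}m\qquad(m\in M).$$

Proposition 2.3(b), followed by (6) and (12), now yields
$$s=\mu(M)<\mu(N)\le\mu\big((Q^n)'\big)\le s,$$
a contradiction.

Thus $s=0$, and $\mathcal C$ is closed under submodules and contragredients. It is also closed under quotients and extensions, so it is a Serre subcategory. McRae's theorem, stated in §1, shows that it is a locally finite abelian ribbon category. Quasi-lisse algebras are strongly finitely generated and have finitely many irreducible modules [AK], which gives the last assertion. ∎

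## 6. Proofs of Theorem B and Corollary C

Both conditions in Theorem B imply that $V$ has finitely many irreducible modules; for the condition on $A(V)$, this follows from Zhu's correspondence [Z]. So §2 applies.

Suppose $A(V)$ has a smallest ideal of finite codimension, and let $r$ be that codimension. Fix an irreducible module $L$. As in [Mi2], we construct its projective cover by bounding the lengths of its covers.

Let $M$ have a unique maximal submodule, with quotient $L$. Then $M$ is generated by a homogeneous vector $v\in M_{\le h_+}$. Since generator modes commute on $\operatorname{gr}M$, the module $M$ is spanned by monomials in generator modes of the form
$$(\text{raising modes})(\text{weight-zero modes})(\text{lowering modes})\,v.$$
The total lowering in a nonzero monomial is at most $h_+-h_-$. So the number of lowering monomials that contribute is bounded independently of $M$.

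The dual of $\Phi_1(M)$ is the space of vectors in $M'$ killed by all lowering modes. This is a finite-dimensional $A(V)$-module [DLM]. Hence the weight-zero modes generate an algebra of dimension at most $r$ on $\Phi_1(M)$. It follows that $\dim\Phi_1(M)$ is bounded independently of $M$, and by (3) so is $\ell(M)$.

Choose such a module $P_L$ of maximal length. Given a surjection $N\to P_L$, choose a minimal submodule $N_0\subset N$ that maps onto $P_L$. Then $N_0$ has a unique maximal submodule, with quotient $L$. By maximality, $N_0\to P_L$ is an isomorphism. So every surjection onto $P_L$ splits, and $P_L$ is a projective cover of $L$. Since all objects have finite length and morphism spaces are finite-dimensional, $\mathcal M$ is finite.

Conversely, suppose $\mathcal M$ is finite, and let $\bar A$ be a finite-dimensional quotient of $A(V)$. The generalized Verma module $M(\bar A)$ of [DLM] has $\Phi_1(M(\bar A))\cong\bar A$, so it lies in $\mathcal M$. It is generated by one vector that is killed by all lowering modes. Therefore
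$$\dim\operatorname{Hom}(M(\bar A),L)\le\dim\Phi_1(L)$$
for every irreducible $L$.

Thus $M(\bar A)$ is a quotient of the fixed projective module $P=\bigoplus_LP_L^{\oplus\dim\Phi_1(L)}$, and $\dim\bar A\le\dim\Phi_1(P)$. Ideals of finite codimension are closed under finite intersections and have bounded codimension, so there is a smallest one. This proves Theorem B. ∎

Under the hypotheses of Corollary C, Theorems A and B both apply. For an irreducible $L\in\mathcal C$, the largest quotient of $P_L$ lying in the Serre subcategory $\mathcal C$ is a projective cover of $L$ in $\mathcal C$. So $\mathcal C$ is a finite ribbon tensor category. If $V$ is rational, then $A(V)$ is finite-dimensional and $\mathcal C$ is semisimple. ∎
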